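\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ni}{\mathcal N}
\newcommand{\di}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\DK}{\mathrm{DK}}

\title{Universality of the phase transition of the Brownian net with killing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Brownian net with killing percolates when its killing rate is below a critical value $\kappa_*$. We prove that this phase transition is sharp and continuous, and that it determines the long-time behaviour of one-dimensional particle systems near the voter model. For every two-type voter model perturbation with an absorbing state, dispersal of finite variance and interaction range of finite mean, the survival threshold is asymptotically $\kappa=\kappa_*b^2$, where $b$ and $\kappa$ are explicit effective rates of selection and death. The equilibrium density converges to the percolation probability of the net. No monotonicity is assumed. In particular, the critical birth rate of the contact process with voting at rate $v$ is asymptotic to $\lambda_*\sqrt v$ with $1/\sqrt2<\lambda_*\le\sqrt2$, which answers a question of Durrett, Liggett and Zhang.
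\end{abstract}

\tableofcontents

\section{Introduction and main results}

The Brownian web \cite{Arr79,TW98,FINR04} describes coalescing Brownian motions issued from all space-time points, and the Brownian net \cite{SS08,NRS10} lets them branch. Newman, Ravishankar and Schertzer \cite{NRS15} added a third mechanism and constructed the \emph{Brownian net with killing} $\Ni^{b,\kappa}$, with branching parameter $b$ and killing rate $\kappa$. This is a continuum model of oriented percolation. Let $\theta_t(b,\kappa)$ be the probability that $\Ni^{b,\kappa}$ contains a path from the origin that is alive at time $t$, and let $\Theta(b,\kappa):=\lim_{t\to\infty}\theta_t(b,\kappa)$. By \cite[Theorem 1.2]{NRS15}, $\Theta(b,\kappa)=\Theta(1,\kappa/b^2)$ for $b>0$, and there is a constant $\kappa_*\in(0,\infty)$ such that
\begin{equation}\label{kstar}
\Theta(1,\kappa)>0\ \text{ for }\kappa<\kappa_*,\qquad \Theta(1,\kappa)=0\ \text{ for }\kappa>\kappa_*.
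\end{equation}

Convergence to the net, with or without killing, was first proved for nearest neighbour systems \cite{SS08,NRS15,NRS17}. Further models were treated in \cite{EFS17,RS26}. Sun, Swart and Yu \cite{SSY24} obtained the first such result for paths that can cross, namely for random walks with weak binary branching and $3+\eta$ moments.

A main motivation for these limit theorems is to understand particle systems close to the voter model. In dimensions $d\ge3$, Cox, Durrett and Perkins \cite{CDP13} showed that such systems are governed by a reaction-diffusion equation, and they used this equation to decide questions of survival and coexistence. It was proposed in \cite{NRS15,NRS17} and \cite[Section 8.1]{SSS17} that the Brownian net with killing should play the same role in one dimension. However, a scaling limit only describes the diffusive time scale, whereas survival is a property of infinite time.

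Two examples show what is missing. For the contact process on $\Z$ with additional voting at rate $v$, Durrett, Liggett and Zhang \cite{DLZ14} proved that the critical birth rate satisfies
\[
1/\sqrt2\le\liminf_{v\to\infty}\lambda_c(v)/\sqrt v\le\limsup_{v\to\infty}\lambda_c(v)/\sqrt v<\infty,
\]
while in all higher dimensions they found the exact asymptotics. They suggested that $1/\sqrt2$ might be the correct constant, and left open both this question and that of a reasonable upper bound. For the Domany--Kinzel automaton \cite{DK84}, field theory \cite{Jan05} and simulations \cite{Lub06} predict that the critical curve is a parabola near the voter point. Rigorous results on this curve can be found in \cite{Lig95,MNR13}.

In this paper, we show that the constant $\kappa_*$ gives the survival threshold in both examples, and in every two-type perturbation of a one-dimensional voter model that has an absorbing state and satisfies natural moment conditions.

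\subsection{Model and main results}

Our first result concerns the net itself.

\begin{theorem}[Sharp and continuous transition]\label{T:net}
\leavevmode
\begin{itemize}
\item[\rm(i)] If $\kappa>\kappa_*$, then $\theta_t(1,\kappa)$ decays exponentially in $t$.
\item[\rm(ii)] The function $\Theta(1,\cdot)$ is continuous on $[0,\infty)$. In particular, $\Ni^{1,\kappa_*}$ does not percolate.
\item[\rm(iii)] We have $1\le\kappa_*<4$.
\end{itemize}
\end{theorem}

We now define the particle systems, which have state space $\{0,1\}^\Z$. In discrete time, every $(x,t)\in\Z\times\N$ is an \emph{update point}. In continuous time, the update points form a rate one Poisson process on $\Z\times(0,\infty)$. The update points carry i.i.d.\ \emph{instructions} $(y,Y,F)$. Here $Y\subset\Z$ is a finite set of \emph{parents}, $y\in Y$ is the \emph{default parent}, and $F:\{0,1\}^Y\to\{0,1\}$ satisfies $F(\mathbf 0)=0$. At an update point $(x,t)$ we set
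\[
\xi_t(x):=F\big((\xi_{t-}(x+z))_{z\in Y}\big),
\]
where $t-$ means $t-1$ in discrete time. Thus $\mathbf 0$ is absorbing.

Write $D:=\max Y-\min Y$, and call an instruction \emph{lethal} if $F(\one)=0$. A non-lethal instruction with $D=0$ is a voter update. The law of the instructions depends on a small parameter $\eps$, and we assume the following.
\begin{itemize}
\item[(A1)] The law $a$ of $y$ does not depend on $\eps$ and has finite variance. The differences of points in its support (in continuous time, the points themselves) generate $\Z$.
\item[(A2)] $\E[D]=O(\eps)$, and $\eta_R:=\limsup_{\eps\downarrow0}\eps^{-1}\E[D;\,D+|y|>R]$ tends to $0$ as $R\to\infty$.
\item[(A3)] $\P(\text{lethal})=O(\eps^2)$.
\end{itemize}

Following default parents backwards in time gives coalescing random walks $X^z$ with step law $a$. Let $\sigma^2$ be their variance per unit time. For a nonempty proper subset $B$ of $Y$, put
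\begin{equation}\label{Lambda}
\Lambda(B,Y):=\lim_{t\to\infty}\E\Big[\Big(\min_{z\in Y\setminus B}X^z_t-\max_{z\in B}X^z_t\Big)^+\Big].
\end{equation}
This limit exists by Lemma \ref{L:walks} below. It is the expected number of translates of $Y$ on which the equilibrium voter interface \cite{CD95}, with ones on the left, shows the pattern $1_B$. The \emph{effective rates} of the model are
\begin{equation}\label{rates}
\begin{aligned}
b^\to_\eps&:=\frac1{\sigma^2\eps}\,\E\sum_B\Lambda(B,Y)\big(F(1_B)-1_B(y)\big),&
b_\eps&:=\frac{b^\to_\eps+b^\leftarrow_\eps}2,\\
b^\leftarrow_\eps&:=\frac1{\sigma^2\eps}\,\E\sum_B\Lambda(Y\setminus B,Y)\big(F(1_B)-1_B(y)\big),\qquad&
\kappa_\eps&:=\frac{\P(\text{lethal})}{\sigma^2\eps^2}.
\end{aligned}
\end{equation}
Informally, $b^\to_\eps$ and $b^\leftarrow_\eps$ are the rescaled speeds at which ones invade to the right and to the left. We set $\Theta(b,\kappa):=0$ when $b\le0<\kappa$.

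\begin{theorem}[Universality of the phase diagram]\label{T:main}
Assume {\rm(A1)--(A3)}, and suppose that $b_\eps\to b$ and $\kappa_\eps\to\kappa$, where $b>0$ or $\kappa>0$.
\begin{itemize}
\item[\rm(i)] If $\kappa>\kappa_*(b^+)^2$, then there are $c,C>0$ such that for all small $\eps$, all initial states and all $t$,
\[
\sup_x\P(\xi_t(x)=1)\le Ce^{-c\eps^2t}\quad\text{and}\quad\E\sum_x\xi_t(x)\le Ce^{-c\eps^2t}\sum_x\xi_0(x).
\]
\item[\rm(ii)] If $\kappa<\kappa_*(b^+)^2$, then for all small $\eps$, the process started from a single one survives with positive probability, and there is a translation invariant stationary law with positive density.
\item[\rm(iii)] In all cases, including the critical one, the process started from $\one$ satisfies
\[
\lim_{\eps\downarrow0}\liminf_{t\to\infty}\P(\xi_t(0)=1)=\lim_{\eps\downarrow0}\limsup_{t\to\infty}\P(\xi_t(0)=1)=\Theta(b,\kappa).
\]
\end{itemize}
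\end{theorem}

\begin{corollary}[Critical values]\label{C:ex}
\leavevmode
\begin{itemize}
\item[\rm(a)] Consider the contact process on $\Z$ in which each particle dies at rate $1$ and gives birth onto each neighbour at rate $\lambda$, and in addition each site copies each neighbour at rate $v$. Then
\[
\lim_{v\to\infty}\lambda_c(v)/\sqrt v=\sqrt{2/\kappa_*}\in(1/\sqrt2,\sqrt2\,].
\]
\item[\rm(b)] In the Domany--Kinzel automaton, a site $x$ becomes occupied with probability $0$, $p$ or $q$ if none, one or both of $x,x+1$ were occupied. Let $q_c(p)$ be the survival threshold in $q\in[p,1]$. Then $1-q_c(p)\sim4\kappa_*(p-\frac12)^2$ as $p\downarrow\frac12$.
\item[\rm(c)] In the discrete net of \cite{SSY24}, each site sends one arrow with law $a$, and with probability $\eps$ a second, independent one. Assume {\rm(A1)}, and delete each site with probability $\delta$. Then the percolation threshold satisfies $\delta_c(\eps)\sim\kappa_*\sigma^2\eps^2$.
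\end{itemize}
\end{corollary}

\begin{remark}
The maps $F$ need not be monotone, and $\xi$ need not have a set-valued dual. For example, consider automata of a fixed finite range that have $\mathbf 0$ as a trap. Suppose their local transition probabilities are within $O(\eps)$ of those of a voter model satisfying (A1), and within $O(\eps^2)$ at $\one$. Such an automaton can be generated by making a voter update with probability $1-C\eps$ and applying a suitable random $F$ otherwise, so it is covered by Theorem \ref{T:main}.
\end{remark}

\begin{remark}
We do not determine the value of $\kappa_*$ or any critical exponent. For a non-monotone model at fixed $\eps$, we also do not claim that there is a single critical point. Theorem \ref{T:main} confines all transitions to a window of relative width $o(1)$, inside which the long-time density is $o(1)$.
\end{remark}

\subsection{Proof strategy}

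\subsubsection{Previous methods}
Long-time behaviour is deduced from a scaling limit through finite-size criteria. In \cite{CDP13} the limit is deterministic, and the criteria come from the theory of reaction-diffusion equations. In one dimension the limit is random and has a phase transition of its own, at an unknown location. To identify the threshold, one needs a criterion for extinction and a criterion for survival that are valid up to the same point $\kappa_*$. Such criteria are classical for a fixed monotone lattice model \cite{Dur84,BG90,BG94}. We need them uniformly in $\eps$, and in a form that is stable under non-monotone perturbations.

\subsubsection{The present approach}
\noindent{\bf Comparison.} We first show that on the diffusive scale, a general model is close to a Domany--Kinzel automaton, uniformly in the initial state. We replace one model by the other on successive short time intervals, as in Lindeberg's method. The necessary density bounds, whose counterparts in \cite{SSY24} come from an auxiliary Bernoulli net, follow here from a renewal inequality.

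\medskip\noindent{\bf Sharpness and continuity.} For the automaton, we adapt Durrett's edge speed arguments \cite{Dur84} to the limit $\eps\downarrow0$. This gives exponential decay above $\kappa_*$ and linear growth below it. At $\kappa_*$ we use the seed construction of Bezuidenhout and Grimmett \cite{BG90}, followed by planar gluing of crossings as in \cite{DTT18}. A single particle is negligible in the limit, so we cannot count particles on the boundary of a box. Instead we use the fact that the chance of surviving for a unit of time and the chance of creating a seed are both governed by the available mass.

\medskip\noindent{\bf Return to the particle system.} For extinction, we turn the comparison, which has an additive error, into a linear contraction. For survival, we use block events that involve only macroscopic mass. Neither step needs monotonicity.

\subsection{Outline}
Section \ref{S:back} collects background. Section \ref{S:comp} proves the comparison, and Section \ref{S:net} studies the phase transition of the net. The upper and lower bounds in Theorem \ref{T:main} are proved in Sections \ref{S:upper} and \ref{S:lower}. Section \ref{S:const} completes the proofs of Theorem \ref{T:net} and Corollary \ref{C:ex}.

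\section{Background}\label{S:back}

We fix a sequence $\eps\downarrow0$ and pass to subsequences freely. Replacing $\eps$ by $(1+o(1))\eps$ affects neither the hypotheses nor the conclusions, so we assume $1/\eps\in\N$. Constants $c,C$ do not depend on $\eps$. They may depend on a fixed time horizon.

\subsection{Lineages and ancestors}

Let $\bar a$ be the mean of $a$. Until Section \ref{S:const}, we place site $x$ at time $t$ at the point $(\eps(x+\bar at),\sigma^2\eps^2t)$, and we measure positions and times in these units. The quantities $y,Y,D,\Lambda$ remain in lattice units. A real position refers to the nearest site. The \emph{mass} of $\xi$ in $J\subset\R$ is $|\xi|_J:=\eps\sum_{x\in J}\xi(x)$.

Each site is now updated at rate $(\sigma\eps)^{-2}$. In discrete time we round time arguments down to the last update time, which turns the time integrals below into sums over updates. In continuous time these integrals come from the Mecke formula.

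The \emph{lineage} $X^x_s$ is the position reached from $x$ by following default parents backwards for a time $s$, which we call the \emph{depth}. It is a martingale with variance $s$. Following all parents gives the set $A_s(x)$ of \emph{ancestors}, and we put $A_s(J):=\bigcup_{x\in J}A_s(x)$. Comparison with a branching process shows that $\E|A_s(x)|$ is locally bounded for fixed $\eps$. Hence $\xi$ is a well-defined Feller process.

\begin{lemma}[Coalescing walks]\label{L:walks}
Let $\tau$ be the coalescence time of $X^x$ and $X^{x'}$, and let $z$ be any site.
\begin{itemize}
\item[\rm(a)] $\P(\tau>t)\le C|x-x'|/\sqrt{t+\eps^2}$.
\item[\rm(b)] $\E[|X^z_t-z|^2;\tau>t]\le\E[\tau\wedge t]\le C|x-x'|\sqrt t$.
\item[\rm(c)] $\E[|X^z_t-z|;\tau>t]\le C|x-x'|$ and $\E|X^x_t-X^{x'}_t|\le C|x-x'|$.
\item[\rm(d)] Finitely many lineages with converging starting points converge in law, together with their coalescence times, to coalescing Brownian motions.
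\item[\rm(e)] The limit \eqref{Lambda} exists, and $\sum_B\Lambda(B,Y)\le CD$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is the standard estimate for the symmetric walk $X^x-X^{x'}$; see \cite[Lemma 2.2]{NRS05}. Optional stopping gives (b), and Cauchy--Schwarz then gives (c). Part (d) follows from Donsker's theorem, because by (a), two lineages at distance $o(1)$ coalesce within time $o(1)$.

For (e), note that $\E\max_{z\in B}X^z_t$ is nondecreasing in $t$ by convexity, and bounded by (c). The limit therefore exists by the identity
\[
\Big(\min_{Y\setminus B}x_z-\max_Bx_z\Big)^+=\sum_{B'\subset Y\setminus B}(-1)^{|B'|+1}\max_{B\cup B'}x_z.
\]
The sum of the left side over $B$ is $\max_Yx_z-\min_Yx_z$, so the bound follows from (c).
\end{proof}

In the proof of Theorem \ref{T:comp} we also allow discrete-time models with $Y\subset\{0,1\}$ in which $a(0)=1-a(1)$ depends on $\eps$ and tends to $\frac12$. Lemma \ref{L:walks} holds uniformly for these models. Their lineages do not cross, so the expectations in \eqref{Lambda} are exactly $1$ for $B=\{0\}$ and $0$ for $B=\{1\}$.

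\subsection{The Domany--Kinzel automaton}

Let $\DK(b,\kappa)$ be the automaton of Corollary \ref{C:ex}(b) with
\[
q=1-\kappa\eps^2/4,\qquad p=q\,(1/2+b\eps/4).
\]
For $b\ge0$ we generate it as follows. The default parent is uniform on $\{0,1\}$, so that $\sigma^2=1/4$. With probability $b\eps/2$ we take $Y=\{0,1\}$, and otherwise $Y=\{y\}$. Independently, the update point is \emph{closed} with probability $\kappa\eps^2/4$. We take $F=0$ at closed points and $F=\max$ elsewhere. For $b<0$ we use $|b|$ and $\min$ instead. In both cases $b^\to_\eps$ and $b^\leftarrow_\eps$ tend to $b$, and $\kappa_\eps=\kappa$.

Let $b\ge0$. We identify configurations with sets and write $\xi^A$ for the process started from $A$. An \emph{open path} moves from parent to child and enters no closed point. Then $\xi^A_t$ is the set of sites reached from $A$ by open paths. We use four standard facts.

\begin{itemize}
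\item[(D1)] \emph{Planarity.} Two paths that cross share a site. Hence, if $r_t$ is the right edge of $\xi_t^{(-\infty,K]}$, $l_t$ is the left edge of $\xi_t^{[-K,\infty)}$, and $l_s\le r_s$ for all $s\le t$, then $\xi^{[-K,K]}_t=\xi^{\one}_t\cap[l_t,r_t]\ne\emptyset$; see \cite[Section 3]{Dur84}.
\item[(D2)] \emph{Edges.} The right edge started from a half-line is dominated by the edge for $\kappa=0$, which is a random walk with steps $\pm\eps/2$ and drift $b$.
\item[(D3)] \emph{Monotonicity.} Since $p\le q$, the process, also when restricted to a strip, can be realized as a monotone function of i.i.d.\ uniform variables. By Harris' inequality, decreasing events are positively correlated. The law is increasing in the initial state and in $b\in\R$, and decreasing in $\kappa$.
\item[(D4)] \emph{Self-duality} \cite{KKST04}. For $b>0$ and $\gamma:=(2p-q)/p^2\sim2b\eps$,
\[
\E(1-\gamma)^{\#(\xi^A_t\cap B)}=\E(1-\gamma)^{\#(A\cap\xi^B_t)}.
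\]
Indeed, $1-\gamma q=(1-\gamma p)^2$, so after one step both sides equal $1-\gamma p$ raised to the number of adjacent pairs in $A\times B$.
\end{itemize}

By \cite[Theorem 1.1]{NRS15}, the set of backward paths of $\DK(b,\kappa)$, stopped at closed points, converges in law to $\Ni^{b,\kappa}$. The convergence is in the Hausdorff metric on compact sets of paths. Paths converge if their starting and ending times converge and they converge locally uniformly.

\section{Comparison with the Domany--Kinzel automaton}\label{S:comp}

The rates \eqref{rates} are bounded by Lemma \ref{L:walks}(e). Passing to a subsequence, we assume that $b^\to_\eps\to b+\mu$, $b^\leftarrow_\eps\to b-\mu$ and $\kappa_\eps\to\kappa$.

\begin{theorem}[Comparison]\label{T:comp}
Let $\xi$ satisfy {\rm(A1)--(A3)}, and let $\tilde\xi$ be $\DK(b,\kappa)$ with the same initial state. For every $m$ and every $f:\{0,1\}^m\to\{0,1\}$,
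\[
\E f\big(\xi_t(x_1+\mu t),\ldots,\xi_t(x_m+\mu t)\big)-\E f\big(\tilde\xi_t(x_1),\ldots,\tilde\xi_t(x_m)\big)\longrightarrow0,
\]
uniformly in the initial state and in $(t,x_1,\ldots,x_m)$ in compact subsets of $(0,\infty)\times\R^m$.
\end{theorem}

\subsection{Density estimates}

Write $k(t):=(t+\eps^2)^{-1/2}$. Let $g$ be a nonnegative linear combination of $1$ and $k$, and let $u\ge0$ be bounded. On any fixed time interval,
\begin{equation}\label{volt}
u(t)\le g(t)+C\int_0^tk(s)u(t-s)\,\di s\quad\text{for all }t\qquad\Longrightarrow\qquad u\le C'g.
\end{equation}
To see this, split the integral at $t/2$ to get $\int_0^tk(s)e^{-\lambda s}g(t-s)\,\di s\le C\lambda^{-1/2}g(t)$. For large $\lambda$, the integral operator is thus a contraction in the norm $\sup_tu(t)e^{-\lambda t}/g(t)$.

\begin{lemma}[Ancestors]\label{L:anc}
Uniformly for $t$ in a bounded interval,
\begin{gather}
d(t):=\E|A_t(0)\triangle A_t(\eps)|\le C\eps k(t),\qquad\E|A_t(0)|\le1+C\sqrt t,\label{anc1}\\
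\limsup_{\eps\downarrow0}\E\big|A_t(0)\setminus[-L,L]\big|\le C/L.\label{anc2}
\end{gather}
In particular, $\E|A_1(J)|\le C_1$ for every unit interval $J$, and a given site belongs to $A_1(\R)$ with probability at most $C\eps$.
\end{lemma}

\begin{proof}
Consider the set of ancestors, at total depth $t$, of the point at depth $s$ on the lineage $X^0$. As $s$ grows, this set decreases from $A_t(0)$ to $\{X^0_t\}$. At an update it loses those ancestors of the parents that are not ancestors of the default parent. The lost set is covered by $D$ symmetric differences between the ancestor sets of adjacent sites. Given the instructions down to that update, it therefore has mean size at most $D\,d(t-s)$. After the coalescence time $\tau$ of $X^0$ and $X^\eps$, the remaining set lies in $A_t(\eps)$. Since $\E D\le C\eps$ and $\P(\tau>s)\le C\eps k(s)$, we obtain
\[
d(t)\le C\eps k(t)+C\int_0^tk(s)d(t-s)\,\di s,\qquad\E|A_t(0)|\le1+\frac C\eps\int_0^td(s)\,\di s.
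\]
Now \eqref{anc1} follows from \eqref{volt}. Summing over adjacent sites gives $\E|A_1(J)|\le C(1+|J|)$ for every interval $J$. Together with translation invariance, this implies the last two claims.

For \eqref{anc2}, give a site $z$ the subadditive weight $w(z):=1\wedge(|z|/L)$, and let $d_w(t)$ be the mean weight of $A_t(0)\triangle A_t(\eps)$. Given the same instructions as before, the lost set has mean weight at most
\[
D\,d_w(t-s)+D\big[w(X^0_s)+w(\eps(D+|y|+|\bar a|))\big]d(t-s).
\]
By (A2), $\E[D\,w(\eps(D+|y|+|\bar a|))]=o(\eps)$. By Lemma \ref{L:walks}(c), $\E[w(X^0_s);\tau>s]\le C\eps/L$, and the same holds for $X^\eps$. Hence
\[
d_w(t)\le\eps\big(C/L+o(1)\big)+C\int_0^tk(s)d_w(t-s)\,\di s,
\]
so that $d_w\le\eps(C/L+o(1))$. Summing the losses along the whole lineage and using $\E w(X^0_s)\le C/L$, we find that $A_t(0)$ has mean weight at most $C/L+o(1)$.
\end{proof}

A random configuration $\zeta$ is \emph{$\rho$-regular} if $\P(\zeta(x)\ne\zeta(x+\eps))\le\rho\eps$ for all $x$. An update is \emph{effective} if its output differs from the type of its default parent.

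\begin{lemma}[Interfaces]\label{L:int}
For $t$ in a bounded interval, $\xi_t$ is $\rho_t$-regular, where $\rho_t\le Ck(t)$ for every initial state, and $\rho_t\le C(1+\rho)$ if $\xi_0$ is $\rho$-regular. Conditionally on the later instructions, effective updates on a lineage occur at time $t$ at mean rate at most $C(1+\rho_t)$.
\end{lemma}

\begin{proof}
Let $\rho_t$ be the best regularity constant. An effective update is lethal or has parents of both types. This has probability at most $C\eps^2+\E[D]\eps\rho_{t-}$, which proves the last claim.

Suppose that $\xi_t(x)\ne\xi_t(x+\eps)$. Then the two lineages either end at sites of different initial type, or meet an effective update before they coalesce. By Lemma \ref{L:walks}, the first event has probability at most $C\eps k(t)$, and at most $C\eps\rho$ if $\xi_0$ is $\rho$-regular. The second has probability at most $C\eps\int_0^tk(s)(1+\rho_{t-s})\,\di s$. Now apply \eqref{volt}.
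\end{proof}

\subsection{The effect of a single update}

Let $\xi_0$ be $\rho$-regular, with $\rho$ independent of $\eps$. By the Arzel\`a--Ascoli theorem, we may assume that its finite dimensional distributions converge, locally uniformly in the positions, to those of a field $\zeta$ with $\P(\zeta(x)\ne\zeta(x'))\le\rho|x-x'|$. Let $\xi^0_t(x):=\xi_0(X^x_t)$ be the voter model driven by the default parents. Define $\zeta_t$ in the same way from $\zeta$ and independent coalescing Brownian motions. By Lemma \ref{L:walks}(d), the finite dimensional distributions of $\xi^0_t$ converge locally uniformly to those of $\zeta_t$.

Fix $t>0$, distinct points $z,z_1,\ldots,z_n$, and a function $g$ of the types at $z_1,\ldots,z_n$ with $|g|\le1$.

\begin{lemma}[Splitting]\label{L:split}
The limit
\[
I^\to:=\lim_{\delta\downarrow0}\delta^{-1}\E\big[g(\zeta_t);\ \zeta_t(z)=1,\ \zeta_t(z+\delta)=0\big]
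\]
exists, as does the limit $I^\leftarrow$ with $0$ and $1$ interchanged. Both are at most $\rho$ in absolute value. For fixed $Y$ and $\emptyset\ne B\subsetneq Y$,
\[
\eps^{-1}\E\big[g(\xi^0_t);\ \xi^0_t(z+\eps\,\cdot)=1_B\text{ on }Y\big]\longrightarrow\Lambda(B,Y)I^\to+\Lambda(Y\setminus B,Y)I^\leftarrow.
\]
This remains true if $t$ and the points on the left are replaced by sequences converging to them.
\end{lemma}

\begin{proof}
{\bf Step 1.} Start two Brownian motions $Z,Z'$ at points $u<u'$ near $z$, and further independent ones near $z_1,\ldots,z_n$. Build the coalescing system by letting each motion follow an earlier one after meeting it. Weighting the law by $(Z'_t-Z_t)/(u'-u)$ turns $(Z'-Z)/\sqrt2$ into a three-dimensional Bessel process, and leaves $Z+Z'$ and the other driving motions unchanged. Therefore
\[
(u'-u)^{-1}\E\big[g(\zeta_t);\ \zeta_t(u)=1,\ \zeta_t(u')=0\big]=\E^*\big[\varphi/(Z'_t-Z_t)\big],
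\]
where $\E^*$ refers to the weighted law and $\varphi$ is a bounded continuous function of the endpoints.

The right side is continuous in $t$ and in all starting points, up to and including $u=u'=z$. Indeed, the Bessel process is continuous in its starting point, and $1/(Z'_t-Z_t)$ is bounded in $L^2$. Moreover, the first meetings with the other motions are almost surely crossings, so the endpoints are almost surely continuous functions of the driving paths. Thus $I^\to$ exists, and so does $I^\leftarrow$. The bound by $\rho$ follows from $\E[Z'_t-Z_t]=u'-u$.

{\bf Step 2.} Let $G(t',\vec u)$ be the Brownian analogue of the expectation in the lemma, at time $t'$ and with arbitrary starting points $\vec u$ indexed by $Y$ and by $1,\ldots,n$. Put $S:=\max_Yu_i-\min_Yu_i$. Then $|G|\le\rho S$.

Three Brownian motions with gaps $s_1,s_2$ avoid each other until time $t'$ with probability at most $s_1s_2/t'$, because the product of the gaps plus the time is a martingale. So outside an event of probability $O(S^2)$, the motions indexed by $Y$ end in at most two groups, which are separated by one of the initial gaps. Step 1 now gives
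\begin{equation}\label{Gexp}
G(t',\vec u)=\Big(\min_{Y\setminus B}u_i-\max_Bu_i\Big)^+I^\to+\Big(\min_Bu_i-\max_{Y\setminus B}u_i\Big)^+I^\leftarrow+S\,e(t',\vec u).
\end{equation}
Here $e$ is bounded, and it tends to $0$ as $t'\to t$ and $\vec u\to(z,\ldots,z,z_1,\ldots,z_n)$.

{\bf Step 3.} Run the discrete lineages to a small fixed depth $\delta$. Let $\vec u$ be their positions, $W$ their largest displacement, and $E$ the event that the lineages from $z+\eps Y$ have not all coalesced. By Lemma \ref{L:walks},
\[
\P(E)\le C\eps/\sqrt\delta,\qquad\E S\le C\eps,\qquad\E[W^2;E]\le C\eps\sqrt\delta.
\]
Off $E$, the pattern $1_B$ is impossible. On $E\cap\{W\le1\}$, the conditional expectation of the quantity in the lemma is $G(t-\delta,\vec u)+o(1)$, uniformly. Since $S\le2W+\eps D$, for $\eta\in(0,1)$ we have
\[
\E[1+S;\,E,\,W>\eta]\le C\eps\sqrt\delta/\eta^2.
\]
Insert \eqref{Gexp} and divide by $\eps$. As $\eps\downarrow0$, the first two terms give the claimed limit by \eqref{Lambda}. The error vanishes if we then let $\delta\downarrow0$, and finally $\eta\downarrow0$.
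\end{proof}

\subsection{Proof of the comparison}

Let $\xi$ and $\tilde\xi$ be any two families of models with the same limiting rates $(b^\to,b^\leftarrow,\kappa)$. Let $\Delta(h,m,\rho)$ be the supremum of
\[
\limsup_{\eps\downarrow0}\big|\E f(\xi_{h_\eps}(\vec x_\eps))-\E f(\tilde\xi_{\tilde h_\eps}(\vec x_\eps))\big|
\]
over Boolean functions $f$ of at most $m$ variables, bounded sequences $\vec x_\eps$, times $h_\eps,\tilde h_\eps\to h$, and sequences of common $\rho$-regular initial laws. The lattices of the two models are identified by a shift of less than $\eps$. We let $\eta_R$ denote the larger of their two quantities in (A2).

\begin{lemma}[Short times]\label{L:short}
For $h\le1$,
\[
\Delta(h,m,\rho)\le C(1+\rho)\,h\,\min\{m,\omega_m(h)\},\qquad\omega_m(h):=m\inf_R\big\{\eta_R+(m+R)\sqrt h\big\}.
\]
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\vec x_\eps$ and the initial laws converge. Evaluate $f$ on the types of $\xi_{h-s}$ at the positions of the lineages at depth $s$. As $s$ goes from $0$ to $h$, this value goes from $f(\xi_h)$ to $f(\xi^0_h)$, and it changes only at effective updates. By Lemma \ref{L:int}, the two expectations differ by at most $Cm(1+\rho)h$. Since $\E f(\xi^0_h)\to\E f(\zeta_h)$ for both models, the first bound follows.

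For the second bound, we compute these changes. At depth $s$, regard $f$ as a function of the types on the distinct lineages. Let $g_i$ be its increment when the $i$-th type is changed from $0$ to $1$. An update on that lineage contributes
\begin{equation}\label{incr}
\big(F(\text{types of the parents})-\text{type of the default parent}\big)\,g_i(\text{other types}).
\end{equation}
In discrete time, the other types are those of the default parents of the other lineages, and the contributions add up unless two updates in the same step are effective. Such a step has probability $O(\eps^3)$, so these steps contribute $O(\eps)$ in total.

We simplify the sum of the terms \eqref{incr} in two ways.

First, we drop the non-lethal updates with $D+|y|>R$, and we replace $F$ by $0$ at lethal updates. This changes a term only when its parents have both types. By (A2) and (A3), $\E[D;\text{lethal}]=o(\eps)$. The mean error is therefore at most $Cm(1+\rho)h\,\eta_R+o(1)$.

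Second, in each remaining term we replace the types in $\xi$ by those in $\xi^0$. The term involves at most $m+R$ sites. Follow their lineages down to time $0$, and evaluate \eqref{incr} on the types along the way. Again the value changes only at effective updates. For a non-lethal term, it is zero once the lineages of the parents have coalesced. The mean time until then, truncated at $h$, is at most $C\eps D\sqrt h$. By Lemma \ref{L:int}, the mean error in such a term is at most $C(m+R)(1+\rho)\eps D\sqrt h$. In a lethal term it is at most $Cm(1+\rho)h$. The lineages meet at most $Cmh\eps^{-2}$ updates on average, so the total error is at most $Cm(m+R)(1+\rho)h^{3/2}$.

It remains to find the limit of the simplified sum. At a fixed depth $s\in(0,h)$, the distinct lineages converge to the distinct positions $z_i$ of coalescing Brownian motions. Only finitely many non-lethal instructions are left, and Lemma \ref{L:split} applies to each of them with $t=h-s$, $z=z_i$ and $g=g_i$. For the lethal terms, we use that $\P(\eps|y|>\delta)=o(\eps^2)$ for every $\delta>0$, by (A1). The contribution of one lineage per unit depth is bounded by $C(1+\rho)$, so dominated convergence applies. By \eqref{rates}, the limit is
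\[
\int_0^h\E\sum_i\Big(b^\to I^\to_i+b^\leftarrow I^\leftarrow_i-\kappa\,\zeta_{h-s}(z_i)\,g_i(\zeta_{h-s})\Big)\di s,
\]
up to an error $Cm\rho h\,\eta_R$ caused by the truncation of the rates. This expression is the same for both models.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:comp}]
{\bf Step 1: regular initial laws.} Divide $[0,t]$ into $n$ equal blocks. Consider the hybrid processes that use $\xi$ in the first $j$ blocks and $\tilde\xi$ in the others. Two consecutive hybrids differ in one block. The configuration entering that block is $C(1+\rho)$-regular by Lemma \ref{L:int}. Given the instructions after the block, the observable is a Boolean function of the types of $m_j$ ancestors. By Lemma \ref{L:anc}, their number and positions are tight, and $\E(m_j-m)^+\le Cm\sqrt t$. Hence
\begin{equation}\label{tele}
\Delta(t,m,\rho)\le n\,\sup\E\,\Delta\big(t/n,m',C(1+\rho)\big),
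\end{equation}
where the supremum is over random integers $m'$ with $\E(m'-m)^+\le Cm\sqrt t$.

Such variables satisfy $\E[m';m'>2m]\le Cm\sqrt t$. For $t\le1$, Lemma \ref{L:short} therefore bounds the right side of \eqref{tele} by $C(1+\rho)t\,[\omega_{2m}(t/n)+m\sqrt t]$. Letting $n\to\infty$ gives
\[
\Delta(t,m,\rho)\le C(1+\rho)\,m\,t^{3/2}\qquad(t\le1).
\]
This bound is linear in $m$. We insert it into \eqref{tele}, now for arbitrary $t$, and let $n\to\infty$ once more. This yields $\Delta(t,m,\rho)=0$.

{\bf Step 2: arbitrary initial states.} Fix a small $h>0$. Since $\xi_h$ is $C/\sqrt h$-regular, Step 1 lets us use $\tilde\xi$ after time $h$. The observable then depends on a tight set of sites at time $h$, of bounded mean size. By Lemma \ref{L:int}, replacing either model by its voter model on $[0,h]$ costs at most $Cm\sqrt h$.

The two voter models give asymptotically the same expectation. Indeed, the probability of a coalescence between depths $h-\delta$ and $h$ is small for small $\delta$, so on that interval the distinct lineages may be replaced by independent walks. By the local central limit theorem, such a walk from $z$ ends on a one with probability $P_\delta\xi_0(z)+o(1)$, where $P_\delta$ is the heat semigroup. The functions $P_\delta\xi_0$ are equicontinuous, so Lemma \ref{L:walks}(d) applies.

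Letting $h\downarrow0$, we conclude that any two families with the same limiting rates are asymptotically equal. The statement is uniform because we allowed arbitrary sequences of initial states, and converging sequences of times and points.

{\bf Step 3: the drift.} Consider the automaton in which the patterns $10$, $01$ and $11$ produce a one with probabilities $\frac12+(b+\mu)\eps/4$, $\frac12+(b-\mu)\eps/4$ and $1-\kappa\eps^2/4$. Generated with $a(0)=\frac12$, it has the same limiting rates as $\xi$. Generated with $a(0)=\frac12+\mu\eps/4$, it has the same limiting rates as $\DK(b,\kappa)$. In the second description, all positions at time $t$ are shifted by $-\mu t+o(1)$. Two applications of Step 2 finish the proof.
\end{proof}

\begin{corollary}[Spread of ancestors]\label{C:spread}
Let $\bar\Phi$ be the standard normal tail. There is a constant $b_0$ such that for all $T,R>0$,
\begin{gather*}
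\limsup_{\eps\downarrow0}\P\big(A_T(0)\not\subset(-R,R)\big)\le2\bar\Phi\Big(\frac{R-b_0T}{\sqrt T}\Big),\\
\limsup_{\eps\downarrow0}\P\big(A_s(0)\not\subset(-R,R)\text{ for some }s\le T\big)\le6\bar\Phi\Big(\frac{R-1-b_0T}{\sqrt T}\Big).
\end{gather*}
\end{corollary}

\begin{proof}
Replace every $F$ by $\max$. The new model has $\kappa=0$, and its rates $b_\eps^\to,b_\eps^\leftarrow$ are bounded by some $b_0$. Started from $[R,\infty)$, it has a one at $(0,T)$ exactly when $A_T(0)$ meets $[R,\infty)$. The first bound now follows from Theorem \ref{T:comp} and (D2).

For the second, stop when an ancestor first leaves $(-R,R)$ and follow its lineage. By Donsker's theorem, for small $\eps$ this lineage ends outside $(-R+1,R-1)$ with probability at least $1/3$.
\end{proof}

\section{The phase transition of the net}\label{S:net}

In this section $\xi$ is $\DK(b,\kappa)$ with $b>0$. We write $\theta^\eps_t:=\P(\xi^\one_t(0)=1)$, which is nonincreasing in $t$.

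\subsection{Density, survival and seeds}

\begin{lemma}[Density and survival]\label{L:dens}
\leavevmode
\begin{itemize}
\item[\rm(a)] $\theta^\eps_t\to\theta_t$ for every $t>0$.
\item[\rm(b)] For every $\eta>0$ there are $t_0,L_0$ such that for $L\ge L_0$, and uniformly for $t$ in compact subsets of $[t_0,\infty)$,
\[
\limsup_{\eps\downarrow0}\E\big|L^{-1}|\xi^\one_t|_{[0,L]}-\Theta\big|\le\eta.
\]
\item[\rm(c)] If $\inf_t\limsup_\eps\P(\xi^{[-K,K]}_t\ne\emptyset)>0$ for some $K$, then $\Theta>0$. Conversely, if $\Theta>0$, then $\sup_t\limsup_\eps\P(\xi^{[-K,K]}_t=\emptyset)\to0$ as $K\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The existence of a path from the origin that is alive at time $t$ is a closed event, so $\limsup\theta^\eps_t\le\theta_t$.

Conversely, fix $\delta'>0$. By compactness, with probability tending to one as $\delta\downarrow0$, all paths of $\Ni^{b,\kappa}$ from the origin stay in $(-\delta',\delta')$ until time $\delta$. A path alive at time $t$ is then approximated by discrete paths that start in $(-\delta',\delta')$ at time $\delta$ and last for a time $t-2\delta$. By Lemma \ref{L:int}, such a discrete path exists with probability at most $\theta^\eps_{t-2\delta}+C\delta'\le\theta^\eps_t+C(\delta+\delta')$. Hence $\theta_t\le\liminf\theta^\eps_t$.

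(b) Choose $t_0$ with $\theta_{t_0}<\Theta+\eta/3$, and let $\xi'\supset\xi^\one_t$ be the configuration obtained by restarting from $\one$ at time $t-t_0$. The densities of $\xi'$ and $\xi^\one_t$ differ by at most $\eta/3+o(1)$. By Corollary \ref{C:spread}, the values of $\xi'$ at two distant sites are with high probability determined by disjoint strips. So the variance of $L^{-1}|\xi'|_{[0,L]}$ is small for large $L$.

(c) By the last claim of Lemma \ref{L:anc},
\begin{equation}\label{surv}
\P(\xi^A_1\ne\emptyset)\le C|A|_\R.
\end{equation}
Write $J=[-K,K]$. From \eqref{surv} and (D4) we get
\[
\P(\xi^J_{t+1}\ne\emptyset)\le C\,\E\big[1-(1-\gamma)^{\#\xi^J_t}\big]=C\,\E\big[1-(1-\gamma)^{\#(\xi^\one_t\cap J)}\big]\le CK\theta^\eps_t,
\]
which proves the first claim. The second follows from (b) and $\P(\xi^J_t=\emptyset)\le\E(1-\gamma)^{\#(\xi^\one_t\cap J)}$.
\end{proof}

Given $K\in\N$, a \emph{seed} with centre $j\in\Z$ is a fully occupied interval $[j-K,j+K]$.

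\begin{lemma}[Seeds]\label{L:seed}
There is $c_K>0$ with the following property, for small $\eps$. Let $\mathcal J\subset\Z$, and let $\xi_0$ have mass $m$ in $\bigcup_{j\in\mathcal J}[j,j+1)$. With probability at least $1-e^{-c_Km}$, for some $j\in\mathcal J$, open paths from $\xi_0$ inside $[j-K-1,j+K+1]$ produce a seed with centre $j$ at time $1$.
\end{lemma}

\begin{proof}
Strips whose indices are congruent modulo $2K+4$ are independent. It therefore suffices to show that $j=0$ succeeds with probability at least $c|\xi_0|_{[0,1)}$.

With probability at least $c$, the lineages from $\pm K$ coalesce by depth $1/2$ and stay in $[-K-\frac12,K+\frac12]$ until that depth. All lineages between them have then coalesced too. By Lemma \ref{L:walks}(a), the union of these lineages has mean size at most $C\eps^{-2}$. By Markov's inequality, we may also require that it has at most $C'\eps^{-2}$ points.

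By the reflection principle and the local central limit theorem, the remaining lineage stays in the strip and ends at any given site of $[0,1)$ with probability at least $c\eps$. Finally, closed points are independent of the lineages, so with probability bounded below, none of the $O(\eps^{-2})$ points used is closed.
\end{proof}

\begin{lemma}[Vacant intervals]\label{L:vac}
If $\kappa>0$, then $\P(\xi^\one_1\cap[-L,L]=\emptyset)\ge e^{-CL}$ for $L\ge1$ and small $\eps$.
\end{lemma}

\begin{proof}
For small $h$, the lineage of a site meets a closed point before depth $h$ with probability at least $\kappa h/2$. The depth at which this first happens is independent of the ancestor sets. By \eqref{anc1}, the closed point is the only ancestor at that depth with probability at least $1-C\sqrt h$, and in that case the site is vacant. Thus $\theta^\eps_1\le1-c$. By Lemma \ref{L:int}, an interval of small fixed length is vacant with probability at least $c/2$. Now apply (D3).
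\end{proof}

\subsection{Sharpness}

\begin{proposition}[Decay or linear growth]\label{P:sharp}
If $\kappa>\kappa_*b^2$, then $\theta_t$ decays exponentially. If $\kappa<\kappa_*b^2$, then along a subsequence there is $\alpha>0$ with the following property. For every $\eta>0$ there is $K\in\N$ such that for all $N$,
\begin{equation}\label{cone}
\liminf_{\eps\downarrow0}\P\Big(\xi^{[-K,K]}_t\text{ is nonempty and equals }\xi^\one_t\text{ on }[-\tfrac{\alpha t}4,\tfrac{\alpha t}4],\text{ for all }t\le N\Big)\ge1-\eta.
\end{equation}
\end{proposition}

\begin{proof}
Let $r_t$ be the right edge of $\xi^{(-\infty,0]}_t$. For integers $m<n$, restart the process at time $m$ from $(-\infty,r_m]$, and let $r_{m,n}$ be the displacement of its right edge by time $n$. Then $r_{0,n}\le r_{0,m}+r_{m,n}$. Moreover, the variables $(r_{jk,(j+1)k})_{j\ge0}$ are i.i.d.\ for each $k$, and the law of $(r_{m,m+k})_{k\ge1}$ does not depend on $m$.

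By (D2), $r_n$ has a Gaussian upper tail, uniformly in $\eps$. It also has an exponential lower tail, because disjoint strips of unit width independently contain an open path of duration $n$ with probability bounded below. Along a subsequence, the array thus converges in law and with its means to an array $\bar r$ that has the same three properties. By the subadditive ergodic theorem \cite[Theorem VI.2.6]{Lig85},
\[
\bar r_n/n\longrightarrow\alpha(b):=\inf_n\E\bar r_n/n\in[-\infty,b]\qquad\text{a.s.}
\]
We keep $\kappa$ fixed and establish three facts.

\emph{If $\alpha(b)<0$, then $\theta_t$ decays exponentially.} For some $n$ and some small $\lambda>0$ we have $\E e^{\lambda\bar r_n}<1$. By subadditivity, $\P(\bar r_{nk}\ge0)\le e^{-ck}$. An open path to the origin starts on one of the two half-lines, so $\theta_{nk}\le2\P(\bar r_{nk}\ge0)$.

\emph{If $\alpha=\alpha(b)>0$, then \eqref{cone} holds and $\Theta>0$.} Choose $K_0$ such that, with probability at least $1-\eta/4$, we have $\bar r_n>\alpha n/2-K_0$ for all $n$. Let $K=K_0+C$ with $C$ large. Suppose that $r_t\le\alpha t/4-K$ at some first time $t\le N$. By the strong Markov property and (D2), with probability at least $1/2$ we then have $r_n\le\alpha n/2-K_0$ for $n=\lceil t\rceil$. So such a time exists with probability at most $\eta/2+o(1)$. The same holds for the left edge, and (D1) gives \eqref{cone}. Lemma \ref{L:dens}(c) gives $\Theta>0$.

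\emph{If $b'>b$, then $\alpha(b')\ge\alpha(b)+b'-b$} along a common subsequence. This is Durrett's argument \cite[Section 3]{Dur84}. Let $r^A_t$ be the right edge of $\xi^A_t$. For $A\subset(-\infty,-\eps]$,
\[
r^{A\cup\{0\}}_t-r^A_t=\big(r^{\{0\}}_t-r^A_t\big)^+\ge r^{(-\infty,0]}_t-r^{(-\infty,-\eps]}_t,
\]
and the right side has mean $\eps$. Now raise the parameter from $b$ to $b'$ one time step after another. Each such change only adds particles. With probability at least $q(b'-b)\eps/4$, it adds one to the right of all the others. There are $4n\eps^{-2}$ steps before time $n$, so $\E r_n$ increases by at least $q(b'-b)n$.

If $\kappa>\kappa_*b^2$, choose $b'>b$ with $\kappa>\kappa_*b'^2$. Then $\Theta(b',\kappa)=0$ by \eqref{kstar}, so $\alpha(b')\le0$ and $\alpha(b)<0$. If $\kappa<\kappa_*b^2$, choose $0<b'<b$ with $\kappa<\kappa_*b'^2$. Then $\Theta(b',\kappa)>0$, so $\alpha(b')\ge0$ and $\alpha(b)>0$.
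\end{proof}

\subsection{The critical point}

\begin{proposition}[Percolation is an open condition]\label{P:crit}
If $\kappa>0$ and $\Theta(b,\kappa)>0$, then $\Theta(b,\kappa+\delta)>0$ for some $\delta>0$. Consequently $\Theta(1,\kappa_*)=0$.
\end{proposition}

\begin{proof}
Let $\eta>0$ be a small absolute constant. By Lemma \ref{L:dens}(c), we can fix $K$ such that $\limsup_\eps\P(\xi^{[-K,K]}_t=\emptyset)\le\eta^3$ for all $t$.

{\bf Step 1: choice of a box.} For a large even integer $L$, let $\hat\xi$ be the process started from $[-K,K]$ that uses only paths inside $[-L,L]$. Let $V_t$ be the event that $\hat\xi_t\ne\emptyset$, and let $H^\pm_t$ be the event that $\hat\xi$ visits $\pm L$ by time $t$. Along a subsequence, the probabilities of these events converge for all integers $L$ and $t$.

Let $T=T(L)$ be the largest integer with $\lim_\eps\P(V_T)\ge1-\eta$. By Lemma \ref{L:vac}, $T\le e^{CL}$. By (D2) and the choice of $K$, $T\to\infty$ as $L\to\infty$.

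If none of $V_{T+1},H^+_{T+1},H^-_{T+1}$ occurs, then the unrestricted process is dead at time $T+1$. By (D3) and symmetry,
\[
\P(V_{T+1}^c)\,\P\big((H^+_{T+1})^c\big)^2\le\eta^3+o(1).
\]
The first factor exceeds $\eta$ in the limit. Hence $\lim_\eps\P(H^\pm_{T+1})\ge1-\eta$.

{\bf Step 2: long paths produce seeds.} Fix any finite set of cells $[j,j+1)\times\{n\}$ with $j,n\in\Z$ and $n\ge0$. Let $m_n$ be the mass of $\hat\xi_n$ in the cells at time $n$, and put $\Sigma:=\sum_n(1\wedge m_n)$. Let $N$ be the number of times $n$ at which some site counted in $m_n$ starts an open path of duration one. Let $Q$ be the event that no cell produces a seed in the sense of Lemma \ref{L:seed}.

Given the past, time $n$ produces no seed with probability at most $e^{-c_K(1\wedge m_n)}$. By \eqref{surv}, it is counted in $N$ with probability at most $C(1\wedge m_n)$. An exponential supermartingale gives $\P(Q,\Sigma\ge s)\le e^{-c_Ks}$. Stopping before $\Sigma$ reaches $s$ gives $\P(N\ge k,\Sigma<s)\le Cs/k$. Therefore
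\begin{equation}\label{many}
\P(Q,\,N\ge k)\longrightarrow0\quad\text{as }k\to\infty,
\end{equation}
uniformly in $\eps$, $L$ and the set of cells.

We apply this twice. First take all cells with $|j|\le L$ and $T/2\le n\le T-1$. On $V_T$ we have $N\ge T/2-1$.

Next take the cells with $L/2\le j\le L$ and $n\le T$. By (D2), the probability that some path in $[-L,L]\times[0,T+1]$ advances by $L^{2/3}$ within one unit after an integer time is at most $C(T+1)Le^{-cL^{4/3}}$. This tends to $0$, because $T\le e^{CL}$. Outside this event, $H^+_{T+1}$ implies $N\ge L^{1/3}/4$.

Now fix $L$ large. By \eqref{many}, for small $\eps$, each of the following three \emph{moves} succeeds with probability at least $1-2\eta$. Starting from a seed with centre $0$, open paths inside $[-2L,2L]$ produce a seed with centre $j$ at an integer time $n\le T+1$, where
\[
\text{(up)}\ \ |j|\le L,\ n\ge T/2;\qquad\text{(right)}\ \ \tfrac L2\le j\le L;\qquad\text{(left)}\ \ \tfrac L2\le-j\le L.
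\]
The first time at which such a seed appears is a stopping time, so moves can be iterated.

{\bf Step 3: crossings.} Put $U:=64(T+1)$. Let $G$ be the event that the following three open paths exist. One runs inside $[-4L,4L]$ from time $0$ to time $2U$. The other two cross $[-15L,15L]$ during $[U,2U]$, one from left to right and one from right to left.

Each of the last two paths is produced by $64$ moves, starting from a seed with centre $\mp16L$. For the first path, we follow each move up by at most two sideways moves, which return the centre to $[-L,L]$. After $512$ such rounds we have reached time $2U$. In total fewer than $2000$ moves are used, so $\P(G)\ge1-4000\eta$.

The three paths have total duration at most $4U$. Raising $\kappa$ by $\delta$ destroys one of them with probability at most $5U\delta$. For $\delta=\eta/U$, we thus have $\P(G)\ge1-4005\eta$ in $\DK(b,\kappa+\delta)$.

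{\bf Step 4: gluing.} Let $G_{i,n}$ be the translate of $G$ by $(10Li,Un)$. Suppose that $G_{i,n}$ and $G_{i\pm1,n+1}$ occur. During $[U(n+1),U(n+2)]$, one of the sideways paths of $G_{i,n}$ first meets the upward path of $G_{i,n}$, and later that of $G_{i\pm1,n+1}$. By planarity, an infinite oriented path of such events yields an infinite open path.

The dependence range of the $G_{i,n}$ is an absolute constant. By \cite{LSS97}, for small $\eta$ they dominate an i.i.d.\ field with density close to one. So for all small $\eps$ in our subsequence, $\DK(b,\kappa+\delta)$ survives from $[-4L,4L]$ with probability at least $1/2$. Lemma \ref{L:dens}(c) gives $\Theta(b,\kappa+\delta)>0$.
\end{proof}

\section{The upper bound}\label{S:upper}

We return to a general model satisfying (A1)--(A3). Write $\theta_T=\theta_T(b^+,\kappa)$, and note that $\theta_T(0,\kappa)=e^{-\kappa T}$. By Theorem \ref{T:comp}, (D3) and Lemma \ref{L:dens}(a),
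\begin{equation}\label{pT}
p_T:=\sup_{\xi_0}\P(\xi_T(0)=1)\le\theta_T+o(1)\qquad(\eps\downarrow0).
\end{equation}
By the Markov property, $\P(\xi_t(0)=1)\le p_T$ for all $t\ge T$. Letting $\eps\downarrow0$ and then $T\to\infty$ proves the upper bound in Theorem \ref{T:main}(iii). When $\kappa\ge\kappa_*(b^+)^2$, we have $\Theta=0$ by \eqref{kstar} and Proposition \ref{P:crit}, so (iii) is complete in that case.

\begin{proof}[Proof of Theorem \ref{T:main}(i)]
Let $J_k:=[k,k+1)$ and $R:=\lceil(b_0+1)T\rceil$. Put $w_k:=p_T$ for $|k|\le R$, and $w_k:=\P(A_T(0)\cap J_k\ne\emptyset)$ for $|k|>R$. For every initial state,
\begin{equation}\label{lin}
\P(\xi_T(x)=1)\le\sum_kw_k\,1\{\xi_0\text{ has a one in }x+J_k\}.
\end{equation}
This is clear if one of the indicators with $|k|\le R$ is nonzero. Otherwise it holds because $F(\mathbf 0)=0$, so that a one must have an ancestor of type one.

By \eqref{pT} and Corollary \ref{C:spread},
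\[
\limsup_{\eps\downarrow0}\sum_kw_k\le(2R+1)\theta_T+\sum_{|k|>R}2\bar\Phi\Big(\frac{|k|-1-b_0T}{\sqrt T}\Big),
\]
where \eqref{anc2} justifies exchanging the limit and the sum. By Proposition \ref{P:sharp}, the right side tends to $0$ as $T\to\infty$. Fix $T$ such that $C_1\sum_kw_k\le1/2$ for all small $\eps$, with $C_1$ as in Lemma \ref{L:anc}.

Now run the process for one unit of time and then apply \eqref{lin}. We obtain
\[
\P(\xi_{T+1}(x)=1)\le\sum_z\Gamma(x,z)\,\xi_0(z),\qquad\Gamma(x,z):=\sum_kw_k\,\P\big(z\in A_1(x+J_k)\big).
\]
The kernel $\Gamma$ is translation invariant and has total mass at most $1/2$. The bound is linear in $\xi_0$, so it can be iterated. This gives geometric decay of $x\mapsto\P(\xi_t(x)=1)$ in both $\ell^\infty$ and $\ell^1$ along multiples of $T+1$. Intermediate times cost a constant factor by \eqref{anc1}.
\end{proof}

\section{The lower bound}\label{S:lower}

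Assume that $b>0$ and $\kappa<\kappa_*b^2$. We work along a subsequence for which Theorem \ref{T:comp} and \eqref{cone} hold. Fix $0<\theta'<\theta''<\Theta$, and put
\[
c_0:=20/\alpha,\qquad M:=4+3c_0(|\mu|+b_0).
\]
An interval of length $2L$ is \emph{good} if it has mass at least $2\theta'L$. A site at time $T$ is \emph{confined} if its ancestors at all depths up to $T$ lie in $[-ML,ML]$.

\begin{lemma}[Block event]\label{L:block}
Let $\eta>0$. If $L$ is large and then $\eps$ is small, the following holds for every $T\in[c_0L,3c_0L]$ and every initial state for which $[-L,L]$ is good. With probability at least $1-\eta$, the confined sites of type one at time $T$ have mass at least $2\theta'L$ in each of the intervals $\mu T+2Li+[-L,L]$, $i=-1,0,1$.
\end{lemma}

\begin{proof}
Consider first $\DK(b,\kappa)$, and choose $K$ such that \eqref{cone} holds with $\eta/10$. By Lemma \ref{L:seed}, with probability at least $1-e^{-2c_K\theta'L}$ there is a seed at time $1$ with centre in $[-L,L]$. For large $L$ we have $\alpha(T-1)/4\ge4L$. By \eqref{cone}, except with probability $\eta/10+o(1)$, the process at time $T$ then agrees on $[-3L,3L]$ with the process restarted from $\one$ at time $1$. By Lemma \ref{L:dens}(b), for large $L$, all three intervals $2Li+[-L,L]$ therefore have mass at least $2\theta''L$ with probability at least $1-\eta/3$.

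By Theorem \ref{T:comp}, the joint moments of the three masses in $\xi_T$, in the intervals shifted by $\mu T$, differ from those of the automaton by $o(1)$. The masses are bounded, so the same holds for the expectation of any continuous function of them. Hence, with probability at least $1-\eta/2$, all three masses in $\xi_T$ are at least $(\theta'+\theta'')L$.

Finally, by Corollary \ref{C:spread} and the choice of $M$, the expected mass of the unconfined sites in these intervals is $o(L)$ when $\eps\downarrow0$ and then $L\to\infty$. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(ii) and (iii)]
Every sufficiently large time can be written as $t_n$, where $0=t_0<t_1<\cdots$ has increments in $[c_0L,3c_0L]$. Call $(i,n)$ good if $\mu t_n+2Li+[-L,L]$ is good at time $t_n$.

Condition on the process up to time $t_n$. For each good $(i,n)$, the translate of the event in Lemma \ref{L:block} has probability at least $1-\eta$, and it makes the points $(i',n+1)$ with $|i'-i|\le1$ good. This event depends only on the instructions in a strip of width $2ML$. The events of one level thus have a dependence range that does not depend on $L$ or $\eta$. By \cite{LSS97}, applied level by level, the good points dominate an oriented site percolation process whose parameter tends to $1$ as $\eta\downarrow0$.

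Start from $\one$, so that all points of level $0$ are good. By the contour argument \cite[Section 10]{Dur84}, each $(0,n)$ is good with probability at least $1-\eta'$, where $\eta'\to0$ as $\eta\downarrow0$. Translation invariance gives
\[
\liminf_{\eps\downarrow0}\liminf_{t\to\infty}\P(\xi_t(0)=1)\ge(1-\eta')\,\theta'.
\]
Since $\theta'<\Theta$ and $\eta$ are arbitrary, this proves (iii). By the Feller property, any Ces\`aro limit of the laws of $\xi_t$ is stationary. It is translation invariant and has positive density.

It remains to start from a single one. Choose a finite subset of the support of $a$ that satisfies the generating condition in (A1). For small $\eps$, a voter update with any default parent in this subset has positive probability. So with positive probability, the lineages of all sites of an interval of length $2L$ meet only voter updates and coalesce. By translation invariance, a single one can therefore fill such an interval. From there, the percolation process survives with positive probability.
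\end{proof}

\section{The critical constant}\label{S:const}

\subsection{Continuity and the examples}

\begin{proof}[Proof of Theorem \ref{T:net}(i) and (ii)]
Part (i) is contained in Proposition \ref{P:sharp}.

Raising $\kappa$ by $\delta$ destroys a given path of duration $t$ with probability at most $\delta t+o(1)$, so $\theta_t(1,\cdot)$ is continuous. Hence $\Theta(1,\cdot)=\inf_t\theta_t(1,\cdot)$ is upper semicontinuous. It is nonincreasing, and therefore left-continuous. By Proposition \ref{P:crit}, it vanishes on $[\kappa_*,\infty)$.

Let $\kappa_j\downarrow\kappa<\kappa_*$. By Theorem \ref{T:main}(iii), we can choose $\eps_j\downarrow0$ such that the limiting density of $\DK(1,\kappa_j)$ at scale $\eps_j$ is within $1/j$ of $\Theta(1,\kappa_j)$. The same theorem, applied to this sequence of models, shows that these densities tend to $\Theta(1,\kappa)$. This proves right-continuity.
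\end{proof}

From now on we use lattice units.

\begin{proof}[Proof of Corollary \ref{C:ex}]
All three models are monotone in their parameters, so it suffices to compute their effective rates. The bounds on the limit in (a) are equivalent to Theorem \ref{T:net}(iii), which is proved below.

(a) Let $\lambda=\ell\sqrt v$, and slow time down by the factor $r:=2v+2\lambda+1$. Take $y$ uniform on $\{-1,1\}$. With probabilities $2v/r$, $2\lambda/r$ and $1/r$, let $(Y,F)$ be $(\{y\},\mathrm{id})$, $(\{0,y\},\max)$ and $(\{y\},0)$. Then $\sigma^2=1$, and lineages do not cross. With $\eps=r^{-1/2}$ we get $\kappa_\eps=1$ and $b_\eps=\lambda/\sqrt r\to\ell/\sqrt2$. The threshold is therefore $\ell=\sqrt{2/\kappa_*}$.

(b) For $p=\frac12+\eps/4$ and $q=1-\kappa\eps^2/4$, the limiting rates are $b=1$ and $\kappa$.

(c) The net percolates exactly when the model with $F=\max$, and with $F=0$ at deleted sites, has positive limiting density. Here $\kappa_\eps=\delta/(\sigma^2\eps^2)$. Let $V$ be the difference of two lineages started from independent sites with law $a$. By \eqref{rates}, both speeds tend to $(2\sigma^2)^{-1}\lim_t\E|V_t|$.

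Let $\bar A$ be the potential kernel of the difference walk. Then $\bar A(V_t)$ is a martingale with mean $1$, and $2\sigma^2\bar A(x)\sim|x|$; see \cite[Section 3.1]{SSY24}, where only finite variance is used for these facts. Since $V$ is eventually absorbed at $0$, we get $\E|V_t|\to2\sigma^2$. So $b=1$.
\end{proof}

\subsection{Bounds on the constant}

\begin{proof}[Proof of Theorem \ref{T:net}(iii)]
By universality, we may use a different model for each bound.

Liggett \cite{Lig95} proved that the Domany--Kinzel automaton with $p\le q$ survives if $p>\frac12$ and $q\ge4p(1-p)$. For $\kappa<1$ and small $\eps$, this applies to $\DK(1,\kappa)$. By Theorem \ref{T:main}(i), it follows that $\kappa_*\ge1$.

For the upper bound, we use the contact process with voting. Let $\lambda=\ell\sqrt v$ with $\sqrt{2/\kappa_*}<\ell\le2$. For large $v$, its upper invariant law $\nu$ has density $\varrho>0$, and $\nu$ is invariant under translations and reflections. For $x\ge0$, put
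\[
g(x):=\nu\big(\xi(0)=0,\ \xi(x)=1\big),\qquad\phi(x):=\nu\big(\xi(0)=1,\ \xi(x)=0,\ \xi(x+1)=1\big).
\]
Stationarity of the means of $\xi(0)$ and of $\xi(0)\vee\xi(x)$ gives $\varrho=2\lambda g(1)$ and, for $x\ge1$,
\[
v\big[g(x+1)+g(x-1)-2g(x)\big]-g(x)+\lambda\big[2g(1)-g(x)+g(x-1)-\phi(x)-\phi(x-1)\big]=0.
\]
Let $z\in(0,1)$ solve $v(1-z)^2/z=1+\lambda(1-z)$. Multiply the equation by $z^x$ and sum over $x\ge1$. The generating function of $g$ cancels. Dividing by $vg(1)$ and dropping the terms $\phi(x-1)$, we obtain
\begin{equation}\label{two}
1+\frac{2\ell^2}{\varrho}\sum_{x\ge1}\phi(x)z^x\le\frac{2\lambda z}{v(1-z)}.
\end{equation}
As $v\to\infty$, we have $\sqrt v(1-z)\to u:=(\ell+\sqrt{\ell^2+4})/2$. So the right side of \eqref{two} tends to $2\ell/u$. This is an increasing function of $\ell$ that equals $1$ at $\ell=1/\sqrt2$. Dropping the sum recovers the bound $\ell\ge1/\sqrt2$ of \cite{DLZ14}.

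To get a strict inequality, it suffices to show that the sum is at least $c\varrho$, with $c$ independent of $\ell\le2$ and of large $v$. With $n:=\lceil\sqrt v\rceil$, we have $z^{2n}\ge c$ and
\[
\sum_{x=n}^{2n-1}\phi(x)\ge\nu\big(\xi(0)=1,\ \xi(n)=0,\ \xi(2n)=1\big).
\]
Run the stationary process for one unit of time, and look backwards from the three sites. Fix a small $h>0$. As in the proof of Lemma \ref{L:vac}, with probability at least $c$, the ancestors of $n$ stay in $(n/2,3n/2)$ until, at some depth less than $h$, they consist of a single site that meets a death. Here we also use that the extreme ancestors are dominated by random walks with drift $O(\sqrt v)$.

Given this event, with probability at least $c$, the lineages of $0$ and $2n$ avoid $[n/2,3n/2]$ until depth $h$, meet no death, and coalesce by depth $1$. Their common endpoint is occupied with conditional probability $\varrho$. In that case the three sites show the pattern $1,0,1$.

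Thus $2\ell/u\ge1+c'$ for all $\ell\in(\sqrt{2/\kappa_*},2]$, with $c'>0$ independent of $\ell$. Hence $\sqrt{2/\kappa_*}>1/\sqrt2$, that is, $\kappa_*<4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arr79} R.~Arratia. \emph{Coalescing Brownian motions on the line}. Ph.D.\ thesis, University of Wisconsin, Madison, 1979.

\bibitem{BG94} C.~Bezuidenhout and L.~Gray. Critical attractive spin systems. \emph{Ann.\ Probab.} 22 (1994), 1160--1194.

\bibitem{BG90} C.~Bezuidenhout and G.~Grimmett. The critical contact process dies out. \emph{Ann.\ Probab.} 18 (1990), 1462--1482.

\bibitem{CD95} J.~T.~Cox and R.~Durrett. Hybrid zones and voter model interfaces. \emph{Bernoulli} 1 (1995), 343--370.

\bibitem{CDP13} J.~T.~Cox, R.~Durrett and E.~Perkins. Voter model perturbations and reaction diffusion equations. \emph{Ast\'erisque} 349 (2013).

\bibitem{DK84} E.~Domany and W.~Kinzel. Equivalence of cellular automata to Ising models and directed percolation. \emph{Phys.\ Rev.\ Lett.} 53 (1984), 311--314.

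\bibitem{DTT18} H.~Duminil-Copin, V.~Tassion and A.~Teixeira. The box-crossing property for critical two-dimensional oriented percolation. \emph{Probab.\ Theory Related Fields} 171 (2018), 685--708.

\bibitem{Dur84} R.~Durrett. Oriented percolation in two dimensions. \emph{Ann.\ Probab.} 12 (1984), 999--1040.

\bibitem{DLZ14} R.~Durrett, T.~Liggett and Y.~Zhang. The contact process with fast voting. \emph{Electron.\ J.\ Probab.} 19 (2014), no.~28.

\bibitem{EFS17} A.~Etheridge, N.~Freeman and D.~Straulino. The Brownian net and selection in the spatial $\Lambda$-Fleming--Viot process. \emph{Electron.\ J.\ Probab.} 22 (2017).

\bibitem{FINR04} L.~R.~G.~Fontes, M.~Isopi, C.~M.~Newman and K.~Ravishankar. The Brownian web: characterization and convergence. \emph{Ann.\ Probab.} 32 (2004), 2857--2883.

\bibitem{Jan05} H.-K.~Janssen. Survival and percolation probabilities in the field theory of growth models. \emph{J.\ Phys.: Condens.\ Matter} 17 (2005), S1973.

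\bibitem{KKST04} M.~Katori, N.~Konno, A.~Sudbury and H.~Tanemura. Dualities for the Domany--Kinzel model. \emph{J.\ Theoret.\ Probab.} 17 (2004), 131--144.

\bibitem{Lig85} T.~M.~Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{Lig95} T.~M.~Liggett. Survival of discrete time growth models, with applications to oriented percolation. \emph{Ann.\ Appl.\ Probab.} 5 (1995), 613--636.

\bibitem{LSS97} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey. Domination by product measures. \emph{Ann.\ Probab.} 25 (1997), 71--95.

\bibitem{Lub06} S.~L\"ubeck. Crossover scaling in the Domany--Kinzel cellular automaton. \emph{J.\ Stat.\ Mech.} (2006); arXiv:cond-mat/0608369.

\bibitem{MNR13} Y.~Mohylevskyy, C.~M.~Newman and K.~Ravishankar. Ergodicity and percolation for variants of one-dimensional voter models. \emph{ALEA} 10 (2013).

\bibitem{NRS10} C.~M.~Newman, K.~Ravishankar and E.~Schertzer. Marking $(1,2)$ points of the Brownian web and applications. \emph{Ann.\ Inst.\ Henri Poincar\'e Probab.\ Stat.} 46 (2010), 537--574.

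\bibitem{NRS15} C.~M.~Newman, K.~Ravishankar and E.~Schertzer. Brownian net with killing. \emph{Stochastic Process.\ Appl.} 125 (2015), 1148--1194; arXiv:1309.5651.

\bibitem{NRS17} C.~M.~Newman, K.~Ravishankar and E.~Schertzer. Perturbations of the voter model in one-dimension. \emph{Electron.\ J.\ Probab.} 22 (2017); arXiv:1607.06058.

\bibitem{NRS05} C.~M.~Newman, K.~Ravishankar and R.~Sun. Convergence of coalescing nonsimple random walks to the Brownian web. \emph{Electron.\ J.\ Probab.} 10 (2005), 21--60.

\bibitem{RS26} K.~Ravishankar and K.~Saha. Convergence of a drainage network model with branching to the Brownian net. arXiv:2610.40555.

\bibitem{SSS17} E.~Schertzer, R.~Sun and J.~M.~Swart. The Brownian web, the Brownian net, and their universality. In \emph{Advances in Disordered Systems, Random Processes and Some Applications}, 270--368. Cambridge University Press, 2017.

\bibitem{SS08} R.~Sun and J.~M.~Swart. The Brownian net. \emph{Ann.\ Probab.} 36 (2008), 1153--1208.

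\bibitem{SSY24} R.~Sun, J.~M.~Swart and J.~Yu. Universality of the Brownian net. arXiv:2401.09370.

\bibitem{TW98} B.~T\'oth and W.~Werner. The true self-repelling motion. \emph{Probab.\ Theory Related Fields} 111 (1998), 375--452.

\end{thebibliography}

\end{document}
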